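\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{THEOREM}
\theoremstyle{definition}
\newtheorem{definition}{DEFINITION}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\eps}{\epsilon}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\av}[1]{[\![#1]\!]}

\begin{document}
\title[Gap Equation for the Many-Body Fermi Gas]{The BCS Gap Equation and the Gor'kov--Melik-Barkhudarov Temperature for the Many-Body Fermi Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the three-dimensional spin-$\frac12$ Fermi gas with a weak, ultraviolet regularized contact attraction, in the thermodynamic limit and without any mean-field approximation. We show that its order parameter, in a pairing field that may be exponentially smaller than the gap, converges to the solution of the BCS gap equation. The transition is located at
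$$
T_*=4^{-1/3}\,\mu\,\frac8\pi\,e^{\gamma-2-r}\,e^{\pi/(2\sqrt\mu a)},
$$
where $a<0$ is the scattering length and the explicit constant $r$ vanishes as the cutoff is removed. This is the temperature predicted by Gor'kov and Melik-Barkhudarov. It is lower than the critical temperature of BCS theory by the factor $4^{-1/3}$.
\end{abstract}
\maketitle

\section{Introduction and Main Result}

At weak coupling, the gap equation of BCS theory \cite{BCS} takes the universal form
\begin{equation}\label{gap}
\delta\,\Phi(\delta,t)=\eta,\qquad
\Phi(\delta,t)=\int_0^\infty\Big(\frac{\tanh(\xi/2)}{\xi}-\frac{\tanh(\sqrt{\xi^2+\delta^2}/2t)}{\sqrt{\xi^2+\delta^2}}\Big)d\xi .
\end{equation}
Here $\delta$ and $t$ are the gap and the temperature in units of the transition temperature, and $\eta\ge0$ is an external pairing field. Let $\delta(t,\eta)$ be the largest solution. Since $\Phi$ increases with $\delta$ and $\Phi(0,t)=\ln t$, one has $\delta(t,0)>0$ exactly when $t<1$. Within BCS theory the transition temperature is known. Hainzl and Seiringer \cite{HS} proved that, at low density and for scattering length $a<0$, it is asymptotic to
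\begin{equation}\label{tbcs}
T_{\rm BCS}=\mu\,\frac8\pi\,e^{\gamma-2}e^{\pi/(2\sqrt\mu a)},
\end{equation}
with $\mu$ the chemical potential and $\gamma$ Euler's constant. For the universality of the gap see \cite{HL}.

BCS theory is an approximation, and its derivation from a many-body Hamiltonian with short-range forces is a well-known open problem (see \cite{HS2}). Gor'kov and Melik-Barkhudarov \cite{GMB} argued in 1961 that (\ref{gap}) survives in the many-body system, but that the polarization of the Fermi sea changes the constant in (\ref{tbcs}). We shall derive both the equation and the corrected constant from the Hamiltonian.

\begin{definition}
Fix $\mu>0$ and a radial $u\in C_c^\infty(\R^3)$ with $0\le u\le1$ and $u(p)=1$ for $|p|\le4\sqrt\mu$. On the fermionic Fock space over a torus of side $L$, let $a_s(x)=L^{-3/2}\sum_pu(p)e^{ipx}a_{p,s}$ and $b(x)=a_\dn(x)a_\up(x)$. For $U>0$ put
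$$
\boxed{\ H(h)=\sum_{p,s}(p^2-\mu)a^*_{p,s}a_{p,s}-U\int b^*b\,dx-h\int(b+b^*)\,dx\ }
$$
Let $\alpha_L(T,h)=\langle b(x)\rangle$ in the Gibbs state at temperature $T$. The \emph{order parameter} $\alpha(T,h)$ is its limit along any sequence $L\to\infty$ on which it converges for all $h>0$. The \emph{critical temperature} $T_c$ is the supremum of all $T$ with $\lim_{h\downarrow0}\limsup_L\alpha_L(T,h)>0$.
\end{definition}

Such sequences exist by Lemma~\ref{ly} below. We write $N=\sqrt\mu/(4\pi^2)$ for the density of states.

\begin{definition}
The \emph{scattering length} $a$ and the cutoff constant $r$ are given by
$$
\frac1{8\pi a}=-\frac1U+\int_{\R^3}\frac{u^4}{2p^2}\frac{dp}{(2\pi)^3},\qquad r=\sqrt\mu\int_0^\infty\frac{1-u^4}{p^2-\mu}\,dp ,
$$
and, with $T_{\rm BCS}$ as in (\ref{tbcs}),
$$
\boxed{\ T_*=4^{-1/3}e^{-r}\,T_{\rm BCS}\ }
$$
\end{definition}

\begin{thm}\label{main}
Let $U\to0$, and let $T,h>0$ depend on $U$ in such a way that
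$$
\frac T{T_*}\to t\in[0,\infty),\qquad\frac h{UNT_*}\to\eta\in[0,\infty),\qquad h\ge T_*^{21/20}.
$$
Then
\begin{equation}\label{eq:main}
\boxed{\ \lim_{U\to0}\frac{U\alpha(T,h)}{T_*}=\delta(t,\eta)\ }
\end{equation}
Moreover, $T_c\le\exp\big(-(1-o(1))/(UN)\big)$.
\end{thm}

The field $h=T_*^{21/20}$ corresponds to $\eta=0$. It is smaller than $T_*$ by a factor exponentially small in $1/U$. For $t<1$ it nevertheless produces the full BCS order parameter, which equals $\pi e^{-\gamma}T_*/U$ at $t=0$. For $t\ge1$ the limit (\ref{eq:main}) vanishes, and since $\alpha$ increases with $h$, this remains true for $h\downarrow0$. Thus between $T_*$ and $4^{1/3}T_*$, BCS theory predicts a gap of order $T_*$ that the gas does not have. In terms of the Hartree-shifted Fermi momentum, $k_F^2=\mu+U\mu^{3/2}/(6\pi^2)$,
$$
T_*=(4e)^{-1/3}\,k_F^2\Big(\frac8\pi e^{\gamma-2-r}+o(1)\Big)e^{\pi/(2k_Fa)} .
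$$
For $r=0$ this is the formula of \cite{GMB}; see also \cite{PPPS}.

The theorem has two limitations. The cutoff $u$ is fixed as $U\to0$. Also, (\ref{eq:main}) locates the transition on the scale of the gap: we do not prove that $\alpha$ stays positive as $h\downarrow0$ at fixed $U$ below $T_*$, and we prove its exact vanishing only for $T\ge T_*^{1-o(1)}$.

BCS theory is known to be exact for the reduced Hamiltonian, which has infinite range \cite{Bog,HP}. For short-range forces, energy expansions such as \cite{GHNS} do not resolve exponentially small effects. The Cooper instability was analyzed perturbatively in \cite{FT,CFS}. In two dimensions, convergent expansions reach $T\ge e^{-c/U}$ with a small constant $c$ \cite{DR,BGM}, and a zero-temperature model is studied in \cite{MU}. In three dimensions, a single scale and the convergent contributions were controlled in \cite{MR,DMR}. We know of no earlier rigorous derivation of the BCS exponent, or of the prefactor, for a three-dimensional short-range Hamiltonian.

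Our proof removes from $H$ the scattering of pairs with very small total momentum. The removed part is treated by the approximating Hamiltonian method \cite{Bog}. Its fluctuations are bounded by a Lee--Yang property, which was found for attractive lattice fermions in \cite{RMZT}. The remaining system is weakly coupled on all scales, and we construct it by a convergent expansion without sectors. The new tool for this is Lemma~\ref{tree}. It combines a norm of Agmon--H\"ormander type \cite{AH} with the observation that odd fermionic operators can be estimated through their anticommutators \cite{Bell,Chr}. Wick-ordered flows and the gain from overlapping loops are taken from \cite{Sal,FST}.

\section{Proof}

Throughout, $U$ is small and $L$ is large depending on all other parameters. We put
$$
A=\ln(1/U),\qquad\sigma=\ln\ln A,\qquad\eps=U^{100},
$$
and write $O_*(X)$ for a quantity bounded by $CA^CX$.

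\subsection{Reduction to a weakly coupled system}

Let $0\le\theta\le1$ be smooth and radial, equal to $1$ for $|q|\le1$ and to $0$ for $|q|\ge2$. With $b_q=\int e^{-iqx}b(x)dx$ and $\varphi\in\R$, let
$$
K_\varphi=L^{-3}\sum_q\theta(q/\Lambda)\,(b_q-\varphi L^3\delta_{q,0})^*(b_q-\varphi L^3\delta_{q,0})\ge0 .
$$
The reference Hamiltonian is $H^\Lambda(h)=H(h)+UK_0$. Let $p^\Lambda_L$ be its pressure and $\alpha_L^\Lambda=\frac12\partial_hp^\Lambda_L$.

\begin{prop}\label{ref}
Fix $\vartheta<1$. Uniformly for $e^{-\vartheta/(UN)}\le\Lambda\le\eps$ and $T_*^2\le\max\{T,h\}\le2\sqrt U$,
$$
\lim_{L\to\infty}\frac{\alpha_L^\Lambda(T,h)}h=\frac1U-N\Phi+o(1+|\Phi|),\qquad\Phi=\Phi(h/T_*,T/T_*).
$$
\end{prop}

We first deduce (\ref{eq:main}) from this.

\begin{lem}\label{ly}
The function $\alpha_L(T,\cdot)$ is analytic with non-negative real part for $\operatorname{Re}h>0$. For $h>0$ and $T\le1$, in the Gibbs state of $H(h)$,
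$$
\langle K_{\alpha_L}\rangle\le CL^3\Lambda^3(1+\alpha_L/h).
$$
\end{lem}

\begin{proof}
Only finitely many modes interact, and we discard the others. Replace $h\int(b+b^*)$ by $\int(gb+g'b^*)$. We claim that the partition function is non-zero, and $\operatorname{Re}\langle b(x)\rangle\ge0$, whenever $\operatorname{Re}g,\operatorname{Re}g'>0$.

Discretize imaginary time and the $x$-integrals, and let $g,g'$ depend on the space-time point $z$. For $U=0$, the Grassmann integral in the variables $(\psi_\up,\bar\psi_\dn)$ and $(\psi_\dn,\bar\psi_\up)$ equals, up to a sign,
$$
\det\begin{pmatrix}\sum_zg_z\,f_z\otimes f_z&\mathsf D^{t}\\-\mathsf D&\sum_zg'_z\,f_z\otimes f_z\end{pmatrix}.
$$
Here the real matrix $\mathsf D$ discretizes $\partial_\tau+p^2-\mu$, and the real vectors $f_z$, which represent $a_s(z)$, span the space. The Hermitian part of this matrix is positive definite, so the determinant is non-zero. It is affine in each $g_z$ and $g'_z$.

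The interaction is restored by applying the operators $1+s\,\partial_{g_z}\partial_{g'_z}$ with some $s>0$. As in \cite{LS}, these preserve the absence of zeros. Indeed, let $P(v,w)$ be affine in each variable and non-zero for $\operatorname{Re}v,\operatorname{Re}w>0$, with $d=\partial_v\partial_wP\neq0$. Then $\partial_wP=d(v+v_0)$, where $\operatorname{Re}v_0\ge0$ by letting $w\to\infty$. Hence $P(v,w)+sd=P(v,w+s/(v+v_0))\ne0$. Finally, the logarithmic derivative of an affine function without zeros in the right half-plane has non-negative real part there. The claim follows from Hurwitz's theorem.

Now take $g=h$ and $g'=h+\zeta e^{iqx}$ with $|\zeta|<h$. Carath\'eodory's inequality, applied to $\zeta\mapsto\langle b(x)\rangle$, bounds the Duhamel variance $v$ of $b_q$ by $2TL^3\alpha_L/h$. Since $\{a_s(x),a_s^*(y)\}$ decays rapidly, $c=\langle[b_q^*,[H,b_q]]\rangle\le CL^3$. By the Falk--Bruch inequality \cite{DLS}, the symmetrized equal-time variance is at most $v+\frac12\sqrt{vc/T}$. Summing over $q$ proves the lemma.
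\end{proof}

By Montel's theorem, $\alpha$ exists and is continuous in $h>0$. We have
$$
H(h)=H^\Lambda(h+U\varphi)+U\varphi^2L^3-UK_\varphi .
$$
Put $f(s)=p_L^\Lambda(s)-(s-h)^2/U$. Since $K_\varphi\ge0$, the pressure of $H(h)$ is at least $f(s)$ for every $s$. By the Peierls--Bogoliubov inequality it is at most $f(h+U\alpha_L)+U\langle K_{\alpha_L}\rangle/L^3$. With $\Delta=h+U\alpha(T,h)$ we obtain, as $L\to\infty$,
\begin{equation}\label{nearmax}
f(s)-f(\Delta)\le C\Lambda^3\Delta/h\qquad\text{for all }s .
\end{equation}
Proposition~\ref{ref} gives, with $\Phi=\Phi(s/T_*,T/T_*)=\ln(\max\{s,T\}/T_*)+O(1)$,
\begin{equation}\label{fprime}
\tfrac12f'(s)=h/U-Ns\big(\Phi+o(1+|\Phi|)\big).
\end{equation}

Let $T\le CT_*$ and $h\le\sqrt U$, so that $\Delta\le2\sqrt U$. We claim that, for a large constant $C_0$,
\begin{equation}\label{boot}
\Delta^{11/10}\le h\le\max\{\Delta^{11/10},CUT_*\}\quad\Longrightarrow\quad\Delta\le C_0T_* .
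\end{equation}
Suppose $\Delta>C_0T_*$, and take $\Lambda=\min\{\Delta^{3/4},\eps\}$. Distinguishing $\Delta\ge U^{10}$ and $\Delta<U^{10}$, one sees that $h/(U\Delta)$ is small compared with $\ln(\Delta/T_*)$. Hence $f'\le-\Delta$ on $[\Delta/2,\Delta]$. This contradicts (\ref{nearmax}), whose right side is at most $C\Delta^{9/4-1/10}$.

The inequality $h>\Delta^{11/10}$ holds at $h=\sqrt U$. By (\ref{boot}), equality can occur only if $h\le(C_0T_*)^{11/10}$. By continuity, the inequality therefore persists down to $h=T_*^{21/20}$. For the fields in the theorem, (\ref{boot}) now yields $\Delta\le C_0T_*$.

Finally take $\Lambda=T_*^{3/4}$, so that the right side of (\ref{nearmax}) is $o(T_*^2)$. By (\ref{fprime}), $f'(\delta T_*)/(2NT_*)$ converges to $\eta-\delta\Phi(\delta,t)$, uniformly for bounded $\delta\ge h/T_*$. The primitive of this limit has the unique maximizer $\delta(t,\eta)$. Hence $\Delta/T_*\to\delta(t,\eta)$, which is (\ref{eq:main}).

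It remains to prove Proposition~\ref{ref} and the bound on $T_c$.

\subsection{A bound on trees}

Let $\Gamma$ be a finite four-dimensional discrete torus. Functions on $\Gamma$ carry an additional index with four values, which we suppress. We write $|Q|$ for the side of a cube and admit only cubes with $1\le|Q|\le R_{\max}$, where $R_{\max}\le e^{C/U}$. For $f$ with values in a Hilbert space, let
$$
\|f\|_\B=\inf\Big\{\sum_n|Q_n|\,\|f_n\|_2\ :\ f=\sum_nf_n,\ \operatorname{supp}f_n\subset Q_n\Big\}.
$$
Then $\|f\|_\B\le\|f\|_1\le CR_{\max}\|f\|_\B$. Translations are isometries, and multiplication by an operator-valued function is bounded by its supremum.

A \emph{field} is a family of operators $\psi(x)$ on a Hilbert space such that $\psi(f)=\sum f(x)\psi(x)$ has norm at most $\|f\|_\B$ for scalar $f$. For a kernel $t$ with four arguments, let $|t|$ be the supremum of the norms, with respect to $\|\cdot\|_\B$, of the operators with kernel
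$$
\sum_{z,z'}t(x,y,z,z')\psi(z)\psi'(z').
$$
The supremum runs over all orderings of the arguments and all pairs of fields whose values anticommute with each other and among themselves. For a kernel with two arguments, $|t|$ is defined in the same way without fields. Such a kernel can be absorbed into an adjacent one, and the norms multiply. A local kernel, also with translated arguments, has $|t|\le1$.

A \emph{leaf} is a family of creation operators $a^*(\xi\delta_x)$, where $\xi$ is a linear map into a finite-dimensional Hilbert space $\mathfrak k$ with $\|\xi f\|\le\|f\|_\B$. This bound extends to Hilbert space valued $f$. \emph{Trees} are defined recursively. A leaf is a tree without vertices. If $P_1,P_2,P_3$ are trees over the same $\mathfrak k$ and $|t|\le1$, then
$$
P(x)=\sum t(x,x_1,x_2,x_3)P_1(x_1)P_2(x_2)P_3(x_3)
$$
is a tree with one more vertex.

\begin{lem}\label{tree}
A tree with $n$ vertices satisfies $\|P(f)\|\le\sigma^n\|f\|_\B$.
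\end{lem}

\begin{proof}
All subtrees are odd in the creation operators, so they anticommute. Choose a path from the root to a leaf and move that leaf to the left. For any vector $v$, the definition of $|t|$ then gives
\begin{equation}\label{path}
P(f)v=\sum_ya^*(\xi\delta_y)g(y),\qquad\|g\|_\B\le\|f\|_\B\|v\|\prod\|P'\|.
\end{equation}
The product runs over the side branches of the path, and $\|P'\|=\sup_f\|P'(f)\|/\|f\|_\B$. The sum in (\ref{path}) has norm at most $CR_{\max}\|g\|_\B$. It has norm at most $\sqrt k\,\|g\|_\B$ if $g$ contains fewer than $k$ particles in the range of $\xi$.

For an odd polynomial $X$ in creation operators, Wick's theorem reads
$$
X^*X+XX^*=\sum_{I\neq\emptyset}(-1)^{|I|-1}(\partial_IX)^*\,\partial_IX ,
$$
where $I$ runs over sets of modes. Therefore $\|Xv\|\le\|(X(a^*+c^*)-X(a^*))\,v\otimes\Omega\|$, where $c^*$ is a second set of creation operators with vacuum $\Omega$. For $X=P(f)$ this means
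\begin{equation}\label{red}
\|P(f)v\|\le\sum_{S\ne\emptyset}\|P_S(f)\,v\otimes\Omega\| .
\end{equation}
Here $S$ runs over sets of leaves, called red, and in $P_S$ these leaves create $c$-particles.

Assume that $\|P\|\le\rho^n$ for all trees with $n\le s$ vertices, where $\rho,s\ge1$. Take a larger tree with $n$ vertices and $m=2n+1$ leaves. Call a subtree big if it has more than $s$ vertices. Let $\beta(P)$ be the sum, over the vertices of $P$, of $(\text{number of big children}-1)_+$. Then $\beta(P)+1$ is the number of minimal big subtrees, so it is at most $n/s$.

We estimate a term of (\ref{red}) in the quotient space with at most $m$ $c$-particles, where the subtrees still anticommute. Use (\ref{path}) along a path to a red leaf which enters a big child containing a red leaf whenever there is one. This costs $\sqrt{|S|}\le2^{|S|}$. Small side branches are bounded by the assumption. Big side branches with a red leaf are treated by such a path again, at a cost $\sqrt m$ each. They occur only at vertices with at least two big children. For big side branches without red leaves we start again from (\ref{red}). By induction on the tree,
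$$
\|P\|\le\rho^n\,m^{\beta(P)/2}\,w(P),\qquad w(P)=\sum_{S\ne\emptyset}2^{|S|}\prod w(P'),
$$
where the product is over the maximal subtrees without red leaves. A leaf has $w=2$, and $w(P)=7w(P_1)w(P_2)w(P_3)$. Hence $w(P)=2\cdot28^n$, and $\|P\|\le(200\rho)^n$ for all $n\le2^s$.

For $s=1$ the assumption holds with $\rho=7\sqrt3$, by (\ref{red}). Iterating, we reach $s=\lceil\ln R_{\max}\rceil$ with $\rho\le C\,200^{\log^*s}$, where $\log^*s$ is the number of binary logarithms needed to bring $s$ below $1$. For larger trees we use only (\ref{path}), along paths that follow big children, and treat big side branches likewise. There are at most $n/s$ paths, each costing $CR_{\max}$, which amounts to $C^n$. Since $200^{\log^*s}$ grows more slowly than any iterated logarithm of $s$, the lemma follows.
\end{proof}

\subsection{The multiscale expansion}

In the setting of Proposition~\ref{ref} let $E=\max\{T,h\}$. For the bound on $T_c$ we treat at the same time the original Hamiltonian, labeled $\Lambda=0$, with $E=T\in[e^{-\vartheta/(UN)},A^{-3}]$. Once $E$ is fixed, $h$ is regarded as a complex variable.

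Write $k=(\omega,\bk)$ and $\int dk=T\sum_\omega L^{-3}\sum_\bk$. For a parameter $\nu=O(U)$, to be chosen, let $e(\bk)=\bk^2-\mu-\nu u^2$ and $k_F^2=\mu+\nu$. The partition function, divided by the free one with dispersion $e$, is the Gaussian Grassmann integral $\E_C\,e^{V^0}$ with $\hat C=u^2/(e-i\omega)$ and
$$
V^0=\iint\bar b\,D_0\,b-\nu\int\bar\psi\psi+h\int(b+\bar b),\qquad\hat D_0(q)=U\big(1-\theta(\bq/\Lambda)\big).
$$
For $\Lambda=0$ the term $\theta$ is absent.

Let $\lambda_j=\lambda_0M^{-j}$, where $\lambda_0$ is a small constant and $M$ is a large power of $2$ depending on $\vartheta$. Define $J\le C/U$ by $A^2E\le\lambda_J<MA^2E$, and take $R_{\max}=1/\lambda_J$. Let $\chi_j=\chi(|e-i\omega|/\lambda_j)$, where $\chi$ is smooth and decreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
$$
\hat C_0=(1-\chi_1)\hat C,\qquad\hat C_j=(\chi_j-\chi_{j+1})\hat C,\qquad C_{\ge j}=\sum_{i=j}^{J-1}C_i ,
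$$
and $S_j=\{|e-i\omega|\le4\lambda_j\}$. Note that $\hat C_j$ vanishes on $S_{j+2}$. The effective interactions are
$$
V^{j+1}(\psi)=\ln\E_{C_j}e^{V^j(\psi+\,\cdot\,)}=\sum_{m,l}h^l\,V^{j+1}_{m,l}(\psi),
$$
where $m$ is the degree in $\psi$.

Fields with momenta in $S_0$ are determined by their values on a space-time lattice $\Gamma$ with spacing of order one. We choose it so that integrals of products of four such fields equal the corresponding lattice sums, and so that the number of points in each direction is a power of $2$. Momentum derivatives are understood as difference quotients.

\begin{lem}\label{mult}
Let $\lambda\ge c\lambda_J$, let $s$ be of order one, and let $|g|\le1$ be supported in $\{|\omega|+||\bk|-s|\le C\lambda\}$. Then $\|g\hat f\|_2\le C\lambda\|f\|_\B$. If also $|\partial^\beta g|\le\lambda^{-|\beta|}$ for $|\beta|\le3$, the kernel $t$ with multiplier $g$ has $|t|\le C$.
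\end{lem}

\begin{proof}
Let $f$ be supported in a cube of side $R$ centered at $0$. If $R\le1/\lambda$, then $|\hat f|^2$ is bounded by a constant times its average against a rapidly decreasing weight of width $1/R$. The support of $g$ meets a ball of radius $1/R$ in measure at most $C\lambda^2R^{-2}$. Hence $\|g\hat f\|_2\le C\min\{1,\lambda R\}\|f\|_2$ for every $R$. Let $R'=\max\{R,1/\lambda\}$. By Leibniz' rule the same bound holds for $(1+|x|/R')^3\,t*f$. Summing over cubes of side $R'$ gives $\|t*f\|_\B\le CR\|f\|_2$.
\end{proof}

Thus $|C_j|\le C/\lambda_j$ for $j\geq1$. Moreover, $C_j$ and $C_{\ge j}$ are Gram matrices of maps $\xi$ of norm $C\lambda_j^{1/2}$, and so, as operators on $\ell^2$,
\begin{equation}\label{loc}
\|1_QC_j1_{Q'}\|+\|1_QC_{\ge j}1_{Q'}\|\le C\lambda_j|Q||Q'| .
\end{equation}
For $C_j$ there is in addition rapid decay in $\lambda_j\operatorname{dist}(Q,Q')$.

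\medskip\noindent\emph{Norms.}
Take a tree graph with vertices of degree $2$ or $4$, place kernels with $|t|\le1$ at the vertices, and sum over the positions on the edges. Attach the Grassmann variables $\psi$ to $m$ of the free ends and leaves to the others. Then take the expectation of the product of the leaves in an even state of the CAR algebra. We call the result an \emph{atom}. For $V$ of degree $m$, let
$$
\|V\|_j=\inf\sum_a|c_a|\,\sigma^{n_a}.
$$
The infimum is over all linear combinations of atoms, with coefficients $c_a$ and $n_a$ vertices of degree $4$, that agree with $V$ on fields with momenta in $S_j$.

By Lemma~\ref{tree}, a constant $V$ is at most $C\|V\|_j$ per unit volume, and the Fourier kernel of any $V$ is at most $(CmR_{\max})^m\|V\|_j$ on $S_j$. For $m=2$ we can do better. Following the path between the two legs shows that an atom is an operator of norm at most $\sigma^n$ for $\|\cdot\|_\B$. After averaging over translations, its Fourier kernel consists of eigenvalues. Hence
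\begin{equation}\label{sup}
\sup_{S_j}|\hat V|\le C\|V\|_j\qquad(m=2).
\end{equation}

A Gaussian Grassmann integral with Gram covariance is a state of the required kind. Indeed, $(a+c^*)/\sqrt2$ and $(a^*-c)/\sqrt2$ obey the anticommutation relations of creation operators, and their vacuum two-point function is $\frac12$. So if atoms are joined by a tree of lines $C_j$, and further legs are integrated with covariance $C_j$ or $C_{\ge j}$, the result is a multiple of an atom. Each tree line costs $C/\lambda_j$, and each integrated leg costs $C\lambda_j^{1/2}$.

To measure smoothness, let $\tau_a$ multiply $\psi_\up,\bar\psi_\dn$ by $e^{iax}$ and $\bar\psi_\up,\psi_\dn$ by $e^{-iax}$, where $a\in2\pi T\Z\times(2\pi/L)\Z^3$. Let $\partial^\beta V$ be the difference quotients of $a\mapsto\tau_aV$ at $0$. For $m=2$ these are the momentum derivatives of the kernel. The point of this definition is that $V^0$ is invariant, although $D_0$ has long range.

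\emph{From now on, $\partial^\beta V_{m,l}$ and its Fourier kernel are measured on scale $j$ in the natural unit $\lambda_j^{2-m/2-l-|\beta|}$, which we suppress.} With this convention let
$$
\N_j(V)=\sum_{m\ge2,\ l\ge0,\ |\beta|\le5}(AU)^{1-m/2}A^{-l}\,\|\partial^\beta V_{m,l}\|_j .
$$
We shall prove by induction, for a suitable $\nu$ and $1\le j\le J$, that
\begin{equation}\label{ind}
\N_j(V^j)\le A^{-1/2},\qquad\sum_{|\beta|\le5}\|\partial^\beta V^j_{2,0}\|_j\le AU .
\end{equation}
Accordingly we assign to $V_{m,l}$ the \emph{order} $m/2-1$, except that $V_{2,0}$ has order $1$.

\begin{lem}\label{step}
Assume (\ref{ind}). Then the cumulant expansion of $V^{j+1}$ converges for $|h|\le\lambda_j/A$, and $\N_{j+1}(V^{j+1}-V^j)\le C/A$. For fixed $m$ and $|\beta|\le5$, the terms of total order at least $n$ in $\partial^\beta V^{j+1}_m$ sum to $O_*(U^n)$ in $\|\cdot\|_j$. In particular, $\|\partial^\beta(V^{j+1}_{2,0}-V^j_{2,0})\|_j\le CA^{1/2}U$.
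\end{lem}

\begin{proof}
The tree formula \cite{SW} writes the $n$-th cumulant as a sum over spanning trees of lines $C_j$. The remaining legs are integrated with covariance $s_{vv'}C_j$, averaged over positive semi-definite matrices $s$ with unit diagonal. This covariance has the same Gram bound as $C_j$.

Let $R$ be large and $\mathsf n=\sum_mR^{m-2}\|V_m\|_j$, and give the external legs the weight $R/4$. By Cauchy's estimate, a vertex with $d$ tree lines contributes at most $d!\,(2/R)^dR^2\mathsf n$. There are $(n-2)!/\prod(d_v-1)!$ trees with given degrees, and $\sum d_v=2n-2$. So the $n$-th term of the expansion has norm at most $(C\mathsf n)^n$ at radius $R/4$. The linear term differs from $V$ by $C\mathsf n/R^2$.

The choice $R^2=1/(AU)$ gives the bound on $\N_{j+1}$ for $\beta=0$, since passing to the next scale divides the radius by $\sqrt M\ge4$. For the second claim take $R$ constant and multiply each $V_{m,l}$ of order $n$ by $z^n$. The expansion converges for $|z|\le c/(AU)$, and Cauchy's estimate in $z$ applies. The last claim follows, because the only term of order one is the contraction of $V_{4,0}$.

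For $\beta\ne0$, interpolate $\tau_aV^j$ and the shifted covariance by their Newton polynomials of degree $5$ in $a$. These obey the same bounds, up to a constant, for complex $|a|\le\lambda_j$. The resulting effective interaction is analytic in $a$ and equals $\tau_aV^{j+1}$ at the interpolation nodes. Cauchy's estimate bounds its difference quotients.
\end{proof}

\noindent\emph{The first step.}
By \cite{PS}, a covariance $g(\bk)/(1-i\omega)$ with $g\in L^1$ has a determinant bound that is uniform in $T$. For a covariance with a determinant bound and an integrable kernel, the cumulant expansion converges in the $L^1$ norms of the kernels when the interaction is small \cite{PS,SW}. Now $\hat C_0$ and its Newton polynomial differ from such a covariance by integrable functions, and their kernels are uniformly integrable. A translation invariant $L^1$ kernel is a superposition of local monomials with translated legs, and these are atoms. A connected graph with $m$ legs has at least $m/2-1$ quartic vertices. Hence $\N_1(V^1)\le C\sigma/A$ and $V^1_{2,0}=O(U)$, which gives (\ref{ind}) for $j=1$.

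As long as (\ref{ind}) holds, the Fourier kernels converge as $L\to\infty$ to rotation invariant limits that are continuous in $\nu$. Indeed, each term of the expansion is a Riemann sum, and the tails are uniformly small.

\medskip\noindent\emph{Wick ordering.}
Let $W^j=\E_{C_{\ge j}}V^j$. Its components have the same orders as those of $V^j$, and $W^J=V^J$. We write
$$
\Sigma_j=W^j_{2,0},\qquad F_j=W^j_{4,0},\qquad Z_j=W^j_{2,1}.
$$
By Wick's theorem, $W^{j+1}-W^j$ is the sum of all graphs with at least two vertices $W^j$, with lines $C_j$ or $C_{\ge j+1}$ and without self-lines, that are connected by their $C_j$ lines. Each graph is bounded by a constant times the product of the norms of its vertices, and Lemma~\ref{step} bounds the sum of all higher orders. Summing the increments, which decay geometrically in natural units, we find, in schematic notation,
\begin{equation}\label{six}
W^j_{6,0}=\sum_{i<j}F_iC_iF_i+O_*(U^3),\qquad W^j_{4,1}=\sum_{i<j}F_iC_iZ_i+O_*(U^2).
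\end{equation}
After inserting this, the increments of $F_j$ and $Z_j$ consist of graphs with two or three vertices $F_i,\Sigma_i,Z_i$, up to errors $O_*(U^4)$ and $O_*(U^3)$, respectively.

Call such a graph \emph{reducible} if it has a bridge. The bridge is a line $C_i$ with $i\le j$ and carries the momentum of an external leg, so the graph vanishes on $S_{j+2}$. Let $G_j$ be $F_j$ without the reducible graphs produced in the preceding step. Then $\|F_j-G_j\|_j=O_*(U^2)$, and on $S_{j+1}$
\begin{equation}\label{flow}
G_{j+1}=G_j+\mathsf B_j(G_j,G_j)+(\text{irreducible three-vertex graphs})+O_*(U^4).
\end{equation}
Here $\mathsf B_j$ is the sum of the bubbles, in which two vertices are joined by two lines. The kernel of such a pair of lines is
$$
P^\pm_j(x)=C_{\ge j}(x)C_{\ge j}(\pm x)-C_{\ge j+1}(x)C_{\ge j+1}(\pm x),
$$
with $+$ for two particles and $-$ for a particle and a hole.

\subsection{The quartic term}

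By (\ref{loc}), $\|(1+\lambda_j|x|)P_j^\pm\|_1\le C$. More precisely, the product of two dyadic slices of $C$ with indices $i,i'$ has $\ell^1$ norm at most $C2^{-|i-i'|}$, and $\|C_j\|_2^2\le N\ln M+C$. Thus
\begin{equation}\label{pnorm}
\|P_j^+\|_1\le N\ln M+C,\qquad C\text{ independent of }M .
\end{equation}
Since $(e-i\omega)^{-2}$ has mean zero on circles in the $(e,\omega)$-plane,
\begin{equation}\label{mean}
|\hat P_j^-(0)|\le C(\lambda_j+T/\lambda_j).
\end{equation}

Choose $\kappa$ on $\R^3$ with $\|\kappa\|_1\le\vartheta^{-1/2}$ such that $\hat\kappa\in C_c^\infty$ equals $1$ near $0$. Let $\widetilde P_j^\pm$ have Fourier transform $\hat\kappa(\eps\bq/\lambda_j)\hat P_j^\pm(q)$. Let $j_0=O(A)$ be the first scale with $\lambda_{j_0}\le\eps^2$.

An \emph{exchange vertex} with kernel $B$ is an expression $\sum B(x-y)(\psi\psi)(x)(\psi\psi)(y)$, with any internal indices. It has $|t|\le\|B\|_1$. We call it \emph{crossed} in a bubble if one line is attached at $x$ and the other at $y$.

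\begin{lem}\label{exch}
Let $j\ge j_0$.

{\rm(a)} Consider a bubble of two exchange vertices with kernels $B,B'$. If the first is crossed and $\hat B$ is supported in $|\bq|\le C\eps$, the bubble has norm at most $C\sigma\eps^2\|B\|_1\|B'\|_1$.

{\rm(b)} An exchange vertex with kernel $P_j^\pm-\widetilde P_j^\pm$ has norm at most $C\sigma\eps^{1/2}$.
\end{lem}

\begin{proof}
Write $\lambda=\lambda_j$.

(a) As all legs lie in $S_j$, we may also cut off the frequency in $\hat B$ at $C\eps$. Then $B=\phi*B*\phi$, where $\phi$ is a rapidly decreasing approximate identity of width $R$, a power of $2$ comparable to $1/\eps$. Expand $B$ and $B'$ in translations and $\phi$ in pieces supported in cubes. It remains to show $|t|\le CR^{-2}$ for
$$
t=R^{-4}\sum_Qf_Q(x)f'_Q(x')\,C^1(x-y)\,C^2(x'-y),
$$
with legs at $x,x',y,y$. Here $Q$ runs over a partition into cubes of side $R$, $|f_Q|,|f_Q'|\le1_Q$, $C^1=C_j$, and $C^2$ satisfies (\ref{loc}). By the decay of $C_j$ we may restrict $x$ and $y$ to cubes of side $1/\lambda$.

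Put $a_i(Q,y)=\|1_QC^i(\cdot-y)\|_2$. A field tested against $f_QC^i(\cdot-y)$ has norm at most $Ra_i(Q,y)$. By (\ref{loc}), the sum of $a_i(Q,y)^2$ over the $Q$ that meet a cube $Q'$ is at most $C\lambda^2\max\{R,|Q'|\}^2$. There are three ways to place the fields.

If they are at $x$ and $x'$, we get a multiplication operator bounded by $R^{-2}\sum_Qa_1a_2\le CR^{-2}$.

If both are at $y$, the operator is block diagonal in $Q$. By (\ref{loc}) it maps a function $f$ supported in $Q'\subset Q$ to one with $\ell^2$ norm at most $CR^{-3}|Q'|\|f\|_2$, supported in $Q$. Its norm is thus at most $CR^{-2}$.

If they are at $x'$ and $y$, the operator has the kernel $K(x,y)=R^{-4}\sum_Qf_Q(x)C^1(x-y)g_Q(y)$ with $\|g_Q(y)\|\le Ra_2(Q,y)$. For $f$ supported in $Q'$, (\ref{loc}) and the Schwarz inequality give
\begin{align*}
\|Kf\|_2&\le CR^{-4}\,\lambda R|Q'|\,\Big(\sum_Q\|g_Qf\|_2^2\Big)^{1/2},\\
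\|K^{t}f\|_2&\le CR^{-3}\,\lambda\max\{R,|Q'|\}\,\min\{R,|Q'|\}\,\|f\|_2 .
\end{align*}
Both are at most $CR^{-2}\lambda|Q'|\|f\|_2$. This suffices, because the images lie in a cube of side $1/\lambda$. Fields at $x$ and $y$ are treated in the same way.

(b) Up to an error in $\ell^1$ that vanishes as $L\to\infty$, we may use the infinite volume multiplier. One of the two lines is $C_j$. Averaging over the direction of the momentum of the other shows that $\hat P_j^\pm$ is a superposition, of bounded total weight, of functions
\begin{equation}\label{shell}
g(\omega,\bq)=\frac1{2s|\bq|}\int_{||\bq|-s|}^{|\bq|+s}\phi(\omega,\rho)\,\rho\,d\rho .
\end{equation}
Here $|s-k_F|\le C\lambda$, and $\phi$ is a smooth bump of width $C\lambda$ at $(0,k_F)$. For $C\lambda\le|\bq|\le2k_F-C\lambda$ we have $g=\lambda g_0(\omega)/|\bq|$, with a smooth bump $g_0$ of width $C\lambda$.

Split $(1-\hat\kappa(\eps\bq/\lambda))g$ smoothly at distance $\sqrt\lambda$ from $|\bq|=2k_F$. In the inner part, a dyadic piece contributes $C\lambda/|\bq|$ to the $\ell^1$ norm of the kernel, and the edge contributes $C\sqrt\lambda$. The total is $C(\eps+\sqrt\lambda)$.

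The outer part $\hat B$ has size $C\lambda$, is smooth on the scale $\lambda$, and lives on $C\lambda^{-1/2}$ shells of width $\lambda$. Compose each leg with a smooth multiplier $\chi'$ that equals $1$ on $S_j$ and has comparable support. If one field is at $x$ and one at $y$, Lemma~\ref{mult} gives the bound $C\sqrt\lambda$.

If both are at $y$, we must bound $\sum K(z,z')\psi(z)\psi'(z')$ with $K=\chi'B(x-\cdot)\chi'$. Let $w=(1+\lambda|\cdot-x|)^{-10}$, so that $\|\psi(wf)\|\le C\lambda^{-1}\|f\|_2$. Let $\chi''$ be a similar multiplier with $\chi''\chi'=\chi'$. The sum is at most
$$
C\lambda^{-2}\|w^{-1}Kw^{-1}\|_{\rm tr}\le C\lambda^{-2}\,\|w^{-1}\chi''w^2\|_{\rm HS}\,\|w^{-2}Kw^{-1}\|_{\rm HS}.
$$
The first Hilbert--Schmidt norm is at most $C/\lambda$. The Fourier kernel of $K$ has size $C\lambda$ and is smooth on the scale $\lambda$. It vanishes unless the two momenta enclose an angle $O(\lambda^{1/4})$, which leaves a set of measure $C\lambda^{9/2}$. So the second norm is at most $C\lambda^{13/4}$. The product is $C\lambda^{1/4}\le C\eps^{1/2}$.
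\end{proof}

We now define an explicit approximation $\widetilde F_j$ to $F_j$, as a sum of two parts. The first is $\iint\bar b\,D_j^+b$, where
$$
D_j^+=D_0*\sum_{n\ge0}\Big(D_0*\sum_{j_0\le i<j}\widetilde P_i^+\Big)^{*n}.
$$
The second consists of the particle-hole bubbles of two local vertices, with $U^2P^-$ replaced by $D_j^-=U^2\sum_{j_0\le i<j}\widetilde P_i^-$. For $j\le j_0$, $\widetilde F_j$ is the bare vertex.

Note that $D_0*\widetilde P_i^+=0$ once $\lambda_i\le c\eps\Lambda$. If $\Lambda=0$, all $\lambda_i$ exceed $T$. In either case (\ref{pnorm}) shows that the contributing scales satisfy
$$
U\sum_i\|\widetilde P_i^+\|_1\le\vartheta^{1/2}(1+C/\ln M)+o(1).
$$
We fix $M$ so that this is less than $1$. Since $\|D_0^{*n}\|_1\le Cn^2U^n$ and $J\le C/U$, we conclude that $\|D_j^\pm\|_1\le CU$. Furthermore, $\hat D_j^+-U$ and $\hat D_j^-$ are supported in $|\bq|\le C\eps$, and $\hat D_j^+(0)=0$ if $\Lambda>0$.

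\begin{lem}\label{quart}
If (\ref{ind}) holds on all scales below $j$, then $\|G_j-\widetilde F_j\|_j=O_*(U^2)$.
\end{lem}

\begin{proof}
For $j\le j_0$ there are only $O(A)$ increments, each $O_*(U^2)$. Let $j\ge j_0$ and expand $\mathsf B_j(\widetilde F_j,\widetilde F_j)$. By Lemma~\ref{exch}(a), the terms in which a non-local vertex is crossed are negligible. The others are exchange vertices whose kernels are convolutions with $P_j^\pm$, and by Lemma~\ref{exch}(b) we may replace $P_j^\pm$ by $\widetilde P_j^\pm$.

The particle-particle term is $D_j^+*\widetilde P_j^+*D_j^+=D^+_{j+1}-D^+_j+O(U^3)$. The particle-hole term of two local vertices is $D^-_{j+1}-D^-_j$. The remaining terms are bounded by $C\sigma U\|D_j^-*\widetilde P_j^-\|_1$. Bernstein's inequality for $\widetilde P_j^-$ gives
$$
\|\widetilde P_i^-*\widetilde P_j^-\|_1\le C\min\big\{1,\ |\hat P_i^-(0)|+\lambda_j/(\eps\lambda_i)\big\},
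$$
and by (\ref{mean}) the sum over $i<j$ is $O(A)$. Hence $\widetilde F_{j+1}=\widetilde F_j+\mathsf B_j(\widetilde F_j,\widetilde F_j)+O_*(U^3)$. By (\ref{flow}), the norms $d_j=\|G_j-\widetilde F_j\|_j$ obey
$$
d_{j+1}\le(1+C\sigma U)d_j+Cd_j^2+O_*(U^3).
$$
The claim follows, since $(1+C\sigma U)^J\le e^{C\sigma}\le A$.
\end{proof}

\subsection{Zero momentum transfer}

For a quartic kernel, let $F(k,p)$ be its value at the incoming momenta $k,-k,p,-p$. This is a matrix in the internal indices. Its \emph{Cooper component} is the coefficient of $\bar\psi_{k\up}\bar\psi_{-k\dn}\psi_{-p\dn}\psi_{p\up}$. Let
$$
\av F_j=\sup_{k\in S_j}\ \sup_{j\le i\le J}\ \frac1{|S_i|}\int_{S_i}|F(k,p)|\,dp .
$$
Contract two legs with an arbitrary multiplier bounded by $1_{S_i}/|S_i|$. By Lemma~\ref{mult} it has a bounded Gram constant, so (\ref{sup}) gives $\av F_j\le C\|F\|_j$. Let $\hat k=\bk/|\bk|$, and let $\Pi_0$ be the static Lindhard function (see the appendix).

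\begin{lem}\label{zero}
Assume (\ref{ind}) up to the scale $j\ge j_0$.

{\rm(a)} There is a function $g_j(\hat k,p)$ with $\av{G_j-g_j}_j=O_*(U^3)$.

{\rm(b)} If $\Lambda>0$, the Cooper component satisfies $\av{G_j+U^2\Pi_0(k_F(\hat k+\hat p))}_j=o(U^2)$.

{\rm(c)} On $S_{j+2}$, the kernel of $V_{2,0}^{j+1}-V_{2,0}^j$ is a constant plus $O_*(U^3)$.
\end{lem}

\begin{proof}
We first isolate the source of smallness. Consider a graph whose vertices are bounded functions, and take the momenta of the lines outside a spanning tree as loop variables. We have $|\hat C_{\ge j}|\le C\sum_{i\ge j}\lambda_i1_{S_i}/|S_i|$. So the absolute value of the graph, averaged over $p\in S_i$, is at most a constant times the expectation of
$$
\prod|\text{vertices}|\prod_{\text{tree lines}}\frac{\lambda_j}{\lambda_j+|e(\bq)|}.
$$
Here $p$ and the loop momenta are independent random points of $S_j$ with uniformly distributed directions.

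Each tree momentum $q$ is an integer combination of these and of $k$. For uniform $\hat p$, the probability that $|\bp+\mathbf Q|$ lies in a bounded interval of length $\rho$ is at most $C\rho/|\mathbf Q|$. Hence, unless $q$ is plus or minus a single one of these momenta, $|e(\bq)|\ge\lambda_j^{1/2}$ outside an event of probability $C\lambda_j^{1/4}$. The graph then gains a factor $\lambda_j^{1/4}\le U^{50}$.

If every tree line carries a single momentum, no line lies on two loops. An irreducible graph with at most three vertices is then a chain of bubbles at zero transfer, possibly with a $\Sigma$ inserted in a line. At zero transfer, $\widetilde F_i$ equals a constant matrix outside an event of probability $C\eps^2$. The Cooper component of this matrix is $\hat D_i^+(0)$.

We apply this to (\ref{flow}). In the three-vertex graphs we replace $F_i$ by $\widetilde F_i$, at a cost $O_*(U^4)$. These graphs are then constant up to $O_*(U^4)$, and for $\Lambda>0$ the constant has no Cooper component.

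In the bubbles with transfer $k\pm p$, write $G_j=\widetilde F_j+\mathcal R$. The term $\widetilde F_j\widetilde F_j$ has the gain just described, and the term $\mathcal R\mathcal R$ is $O_*(U^4)$. For the mixed term, let $\mathcal E$ be the event that the tree momentum lies in the support of $\hat C_j$. The Schwarz inequality bounds this term by
$$
CU\,\mathrm{Prob}(\mathcal E)^{1/2}\,\big(\E\,|\mathcal R|^21_{\mathcal E}\big)^{1/2}.
$$
The last expectation is dominated by a two-leg graph in which $\mathcal R$ and its conjugate are joined by three lines, one of them a smooth majorant of $1_{\mathcal E}$. By (\ref{sup}) it is at most $C\|\mathcal R\|_j^2$, so the mixed term is negligible too. Altogether, in $\av{\cdot}_{j+1}$,
\begin{equation}\label{ricc}
G_{j+1}(k,p)=G_j(k,p)+\int G_j(k,p')w_j(p')G_j(p',p)\,dp'+c_j+O_*(U^4),
\end{equation}
with a constant matrix $c_j$ and $|w_j|\le C1_{S_j}/|S_j|$. In the Cooper channel, $w_j=|\hat C_{\ge j}|^2-|\hat C_{\ge j+1}|^2$.

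Up to $O_*(U^3)$, the initial value $G_{j_0}$ is the bare vertex plus its bubbles with kernel $\sum_{i<j_0}P_i^\pm$. At transfer $k\pm p$ the term $\theta$ in $\hat D_0$ is negligible, having small support. By (\ref{shell}), $|\hat P_i^\pm|\le C\lambda_i/|\bq|$ and $|\partial\hat P_i^\pm|\le C/\lambda_i$. Hence moving $k$ and $p$ to the Fermi sphere changes these bubbles by at most $C(\lambda_{j_0}/|\bq|)^{1/2}$. This proves (a) for $j=j_0$. By (\ref{ricc}), the distance of $G_j$ from the functions of $(\hat k,p)$ grows in one step by at most a factor $1+C\sigma U$ and a term $O_*(U^4)$. This proves (a), also on the scale $j+1$.

For $\Lambda>0$, only the particle-hole bubble contributes to the Cooper component of $G_{j_0}$. Adding the missing lower scales changes it negligibly and gives
$$
U^2\int\hat C(p')\hat C(p'+q)\,dp'=-U^2\big(\Pi_0(\bq)+o(1)\big),\qquad q=(0,k_F(\hat k+\hat p)).
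$$
Since $c_j$ has no Cooper component, all later increments in (\ref{ricc}) are $O_*(U^4)$. This proves (b).

For (c), we expand $\Sigma_{j+1}-\Sigma_j$, and also $V^i_{2,0}-\Sigma_i$ for $i=j,j+1$, up to $O_*(U^3)$, using (\ref{six}). The terms of order one are $\int G_i(k,p)\hat C_{\ge i}(p)dp$. By (a) they depend only on $\hat k$, up to $O_*(U^3)$. In the graphs of order two we replace $F$ by $\widetilde F$. The reducible ones vanish on $S_{j+2}$. Those with three lines between the two vertices have the gain. In the remaining ones $k$ enters through a single vertex at zero transfer, so they are constant up to a negligible error. By rotation invariance, the function of $\hat k$ can be replaced by a constant.
\end{proof}

Keeping only the terms of order one, we also see that, for every $j\ge1$,
\begin{equation}\label{crude}
V^{j+1}_{2,0}-V^j_{2,0}\quad\text{and}\quad V^j_{2,0}-\Sigma_j\quad\text{are constant on $S_j$ up to }O_*(U^2).
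\end{equation}

\subsection{Completion of the induction}

Let $\nu_j$ be the infinite volume value of $\operatorname{Re}\Sigma_j$ at $\omega=\pi T$, $|\bk|=k_F$, in natural units. Assume that (\ref{ind}) and $|\nu_i|\le U^{3/2}$ hold on all scales $i\le j$. We prove (\ref{ind}) for $j+1$.

\emph{The quadratic term.} The increments of $V_{2,0}$ have fifth derivatives $O_*(U)$. Interpolate this with Lemma~\ref{zero}(c). The first derivatives of the $i$-th increment on $S_{i+3}$ are then $O_*(U^{13/5})$ for $i\ge j_0$. For $i<j_0$ they are $O_*(U^{9/5})$, by (\ref{crude}), and $\partial V^1_{2,0}=O(U^2)$. The sum over all scales is $o(U^{3/2})$.

With (\ref{crude}) for the last increments, this shows that $\Sigma_j$ varies on $S_j$ by $O(U^{3/2})$. Its imaginary part is odd in $\omega$. Hence
\begin{equation}\label{sigma}
\sup_{S_j}|\Sigma_j|\le CU^{3/2}.
\end{equation}
Together with Lemma~\ref{step}, this bounds the kernel of $V^{j+1}_{2,0}$ and its first derivatives on $S_j$ by $CA^{1/2}U$. For $2\le|\beta|\le5$ the increments sum geometrically, and $\|\partial^\beta V_{2,0}^{j+1}\|_j\le CA^{1/2}U$. After a smooth cutoff to $S_j$, Lemma~\ref{mult} gives the same bound in $\|\cdot\|_{j+1}$ for $|\beta|\le1$. This proves the second inequality in (\ref{ind}).

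\emph{The other terms.} Those with $m/2+l+|\beta|\ge3$ contract by a factor $M$ when the unit is changed. By Lemma~\ref{step} they contribute at most $A^{-1/2}/M+C/A$ to $\N_{j+1}$. By Lemma~\ref{quart}, $\|V^{j+1}_{4,0}\|_{j+1}\le C\sigma U$, which contributes $C\sigma/A$. Finally, apart from reducible graphs, which are $O_*(U)$ and do not accumulate, the increment of $Z_i$ is its bubble with $F_i$ plus $O_*(U^2)$. Hence $\|V^{j+1}_{2,1}\|_{j+1}\le Ce^{C\sigma}$, which contributes $Ce^{C\sigma}/A$. The sum is less than $A^{-1/2}$, as required.

\emph{The choice of $\nu$.} We have $\nu_{j+1}=M\nu_j+O_*(U^2)$, and
$$
\lambda_1\nu_1=U\big(\mu^{3/2}/(6\pi^2)+o(1)\big)-\nu .
$$
Suppose $\nu_j$ maps a closed interval of $\nu$'s onto $[-U^{3/2},U^{3/2}]$. Then the range of $\nu_{j+1}$ contains this set, so by continuity $\nu_{j+1}$ maps a closed subinterval onto it. We thus find a value
\begin{equation}\label{nu}
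\nu=U\mu^{3/2}/(6\pi^2)+o(U)
\end{equation}
for which (\ref{ind}) and (\ref{sigma}) hold for all $j\le J$.

\subsection{The last scale}

We begin with the bound on $T_c$, so let $\Lambda=0$. By Lemma~\ref{mult}, the remaining covariance $\chi_J\hat C$ obeys the bounds of a single scale up to a factor $A^C$. For $|h|\le A^{-C'}T$ with $C'$ large, the tree expansion of the last integral therefore converges. The pressure is analytic and even in this disc, and bounded uniformly in $L$. Hence $\alpha_L=O(h)$, uniformly in $L$. For $T\ge A^{-3}$ the full covariance has $L^1$ norm $O_*(1)$, and the first step alone gives the same conclusion. Thus $T_c\le e^{-\vartheta/(UN)}$ for every $\vartheta<1$ and small $U$.

Now let $\Lambda>0$. We use only Cooper components, and put $\pi_j=\int w_j$. Then
$$
U\sum_{j<J}\pi_j=y+o(1),\qquad y=UN\ln(1/E).
$$
By the argument of Lemma~\ref{zero}, the irreducible three-vertex graphs in $Z_{i+1}-Z_i$ are $O_*(U^3)$ for $i\ge j_0$. For $i<j_0$ they are $O_*(U^2)$. The reducible graphs are $O_*(U^{3/2})$ by (\ref{sigma}), and only those of the last step survive on $S_j$. In the first step, the irreducible term of order one vanishes because $\hat D_0(0)=0$. So, for $j\ge2$ and $k\in S_j$,
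$$
Z_j(k)=1+\sum_{1\le i<j}\int F_i(k,p)w_i(p)Z_i(p)\,dp+O_*(U^{3/2}).
$$
This holds for the coefficients of both $b$ and $\bar b$. Here $\av{F_i}_i=O_*(U^2)$, and by (\ref{sigma}) $\av{F_i-G_i}_i=O_*(U^{5/2})$ for $i\ge2$. Let $\bar\Pi=N(1+\ln4)/3$ be the average of $\Pi_0$ over the Fermi sphere, computed in the appendix. Lemma~\ref{zero}(b) yields
\begin{equation}\label{z}
Z_j(k)=1-U^2\bar\Pi\sum_{i<j}\pi_i+o(U).
\end{equation}

The increment of $W^j_{0,2}$ per unit volume is $\int w_jZ_j^2+O_*(U^{3/2})$. Indeed, each graph of order one contains either $\Sigma_j$ or the Cooper component of $F_j$. Let ``free'' refer to the same expansion started from $V^0=h\int(b+\bar b)$. By (\ref{z}), $V^J_{0,2}$ differs from its free value by
\begin{equation}\label{x}
X=\sum_j\int w_j(Z_j^2-1)+o(1)=-\bar\Pi\,y^2+o(1).
\end{equation}

It remains to check that all other differences are negligible. Let $Y^j(h)$ be the matrix kernel of the quadratic part of $V^j$. For $|h|\le\lambda_j/A$, Lemma~\ref{step} shows that, up to $O_*(U)$,
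$$
Y^{j+1}=Y^j(1-\hat C_jY^j)^{-1},
$$
and the constant term increases by $\frac12\int\operatorname{tr}\ln(1-\hat C_jY^j)$. The free recursion is the same without errors. The coefficients of $h^0$ and $h^1$ in $Y^j-Y^j_{\rm free}$ are $O_*(U)$, by (\ref{ind}) and (\ref{z}). On the higher coefficients the recursion contracts, by a factor $1/M+o(1)$. Hence $Y^j-Y^j_{\rm free}=O_*(U)$ on every scale. For $|h|\le2E$, the powers $h^4,h^6,\dots$ in the constant term thus differ from the free ones by $O_*(U)E^2$ in total, in absolute units.

In the last integral we put $Y^J$ into the Gaussian measure. In the free case the resulting covariance is a bounded multiple of $\chi_J$ times the BCS propagator, whose denominator is $\omega^2+e^2+h^2$. It is at most $C/E$ on the disc $|h|\le2T$ if $E=T$, and on the disc $|h-E|\le E/10$ otherwise. On this disc, replacing $Y^J_{\rm free}$ by $Y^J$ changes the pressure by $O_*(U)E^2$. The new covariance obeys the single-scale bounds up to $A^C$, so by the tree expansion the terms with $m\ge4$ also contribute $O_*(U)E^2$. Thus
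$$
p^\Lambda(h)=p_{\rm free}(h)+\text{const}+Xh^2+O_*(U)E^2,
$$
with an analytic error, which is even if $E=T$. Cauchy's estimate gives, at the given real $h$,
$$
\lim_{L\to\infty}\frac{\alpha_L^\Lambda}h=\Pi_\nu+X+O_*(U),\qquad\Pi_\nu=\int u^4\,\frac{\tanh(\sqrt{e^2+h^2u^4}/2T)}{2\sqrt{e^2+h^2u^4}}\frac{d\bk}{(2\pi)^3}.
$$
Inserting (\ref{x}) and formula (\ref{pi}) of the appendix, we arrive at
$$
\lim_{L\to\infty}\frac{\alpha_L^\Lambda}h=\frac1U-N\Phi+\frac N3\big(\ln4+y-(1+\ln4)y^2\big)+o(1).
$$
The bracket vanishes at $y=1$, and $y=1+O(U(1+|\Phi|))$ is bounded. This proves Proposition~\ref{ref} and completes the proof of Theorem~\ref{main}.

\appendix
\section{The Constants}

Two particles with opposite spins and total momentum zero have the Hamiltonian $2p^2-U|u^2\rangle\langle u^2|$. Its $T$-matrix at zero energy, which by definition equals $8\pi a$, is a geometric series. Summing it gives the formula for $a$ in Definition~2.

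Let $\Pi_{\nu=0}$ denote the integral $\Pi_\nu$ with $e=p^2-\mu$. We use the asymptotics \cite{HS}
$$
\int\Big(\frac{\tanh((p^2-\mu)/2T)}{2(p^2-\mu)}-\frac1{2p^2}\Big)\frac{dp}{(2\pi)^3}=N\Big(\ln\frac\mu T+\gamma-2+\ln\frac8\pi\Big)+o(1).
$$
Inserting a factor $u^4$ in the integrand lowers the right side by $Nr+o(1)$. Since $1/(8\pi aN)=\pi/(2\sqrt\mu a)$, it follows that $\Pi_{\nu=0}=1/U+(N/3)\ln4+o(1)$ at $T=T_*$, $h=0$. Passing to general small $T$ and $h$ subtracts $N\Phi+o(1)$. By (\ref{nu}), the shift $\nu$ multiplies the density of states by $1+UN/3+o(U)$, which adds $Ny/3+o(1)$. Hence
\begin{equation}\label{pi}
\Pi_\nu=\frac1U-N\Phi+\frac N3(\ln4+y)+o(1).
\end{equation}

For $|\bq|\le2k_F$, the static particle-hole bubble at $T=0$ involves only momenta below $3k_F$, where $u=1$. With $s=|\bq|/(2k_F)$, it is given up to $o(1)$ by the Lindhard function
$$
\Pi_0(\bq)=N\Big(\frac12+\frac{1-s^2}{4s}\ln\frac{1+s}{1-s}\Big).
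$$
For $\bq=k_F(\hat k+\hat p)$ with uniform $\hat p$, the variable $s$ has density $2s$ on $[0,1]$. An integration by parts gives
$$
\bar\Pi=\frac N2+\frac N3\int_0^1\Big(\frac2{1+s}-s\Big)ds=\frac N3(1+\ln4).
$$

\end{document}
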